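\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}

\newcommand{\CC}{{\mathbf{C}}}
\newcommand{\FF}{{\mathbf{F}}}
\newcommand{\QQ}{{\mathbf{Q}}}
\newcommand{\RR}{{\mathbf{R}}}
\newcommand{\ZZ}{{\mathbf{Z}}}
\newcommand{\OO}{{\mathcal{O}}}

\begin{document}

\title[Jacobians with small factors]
{Genus bounds for curves over number fields\\ whose Jacobians have small factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Curve, Jacobian, genus, isogeny, stable reduction, Faltings height}
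\subjclass[2020]{Primary 11G30; Secondary 11G10, 11G20, 14H40}

\begin{abstract}
Let $A$ be a $d$-dimensional abelian variety over a number field $K$.
We show that if $C$ is a curve over $K$ and every simple isogeny factor
of $\Jac C$ is a factor of $A$, then the genus of $C$ is at most
$c\max(1,h(A))^{\kappa}$. Here $h$ is the Faltings height, $\kappa$
depends only on $d$, and $c$ depends only on $d$ and $[K:\QQ]$.

This follows from a bound that involves no heights and holds over every
discretely valued field with finite residue field. If a Jacobian is
isogenous to a product of powers of pairwise non-isogenous simple abelian
varieties of bounded dimension, then the genus is polynomially bounded in
terms of the exponent of the kernel and the polarization degrees and
discriminants of the factors.

As an application, we show that the Frey--Mazur conjecture forces a
completely split Jacobian of large dimension $g$ over $\QQ$ to have at
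least $g^{\delta}$ pairwise non-isogenous elliptic factors, for some
constant $\delta>0$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

Over a fixed finite field, the Jacobian of a curve of large genus must
have a simple factor of large dimension. This was proved by
Serre~\cite{serre}, using work of Tsfasman and Vl\u adu\c t~\cite{TV},
and it was made explicit by Elkies, Howe, and Ritzenthaler~\cite{EHR}.
Over a number field the corresponding statement is open. It is not even
known whether the genus is bounded when the Jacobian is isogenous to a
product of elliptic curves, a question that goes back to Ekedahl and
Serre~\cite{ES}. One cannot simply reduce modulo a prime, because the
curve may have bad reduction at all small primes. In this article we
prove a version of Serre's theorem that allows arbitrary reduction, at
the price of a polynomial dependence on the isogeny.

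If $A$ is an abelian variety, we write $\Tr$ for the trace of an
endomorphism on a Tate module of $A$. The \emph{discriminant} of $A$ is
the positive integer
\[
\disc A=\bigl|\det\bigl(\Tr(\omega_j\omega_k)\bigr)\bigr|,
\]
where the $\omega_j$ form a $\ZZ$-basis of $\End A$. The \emph{exponent}
of an isogeny is the least positive integer that kills its kernel.

\begin{theorem}
\label{T:main}
Let $K$ be a field with a discrete valuation whose residue field is
$\FF_q$. Let $A_1,\ldots,A_s$ be pairwise non-isogenous simple abelian
varieties over $K$ of dimension at most $d$, let $C$ be a curve of genus
$g$ over $K$, and let
\[
\psi\colon \Jac C\longrightarrow A_1^{m_1}\times\cdots\times A_s^{m_s}
\]
be an isogeny. Suppose that $\psi$ has exponent at most $n$, and that
each $A_i$ has discriminant at most $n$ and a polarization of degree at
most $n$. Then
\[
g\le c\,n^{\kappa},
\]
where $\kappa$ depends only on $d$, and $c$ depends only on $q$ and $d$.
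\end{theorem}

\begin{remark}
The constants do not depend on $s$ or on the ramification of $K$. The
difficulty lies in the repeated factors. If the $m_i$ are bounded, then
$C$ has many maps of low degree to the $A_i$, and Castelnuovo's
inequality bounds its genus. But even an isomorphism $\Jac C\cong A^m$
supplies no obvious map of low degree when $m$ is large, because
unimodular lattices of large rank need not have short vectors.
\end{remark}

Over a number field we can control $n$ by isogeny estimates, uniformly
in the multiplicities $m_i$. This gives a bound with no hypothesis on
the isogeny.

\begin{corollary}
\label{C:height}
Let $A$ be a $d$-dimensional abelian variety over a number field $K$ of
degree $D$, and let $C$ be a curve of genus $g$ over $K$. If every simple
isogeny factor of $\Jac C$ is an isogeny factor of $A$, then
\[
g\le c\,\max(1,h(A))^{\kappa},
\]
where $\kappa$ depends only on $d$, and $c$ depends only on $d$ and $D$.
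\end{corollary}

The closest earlier results that we know concern elliptic factors.
Kukulies~\cite{kukulies} bounded the genus of a curve over a number field
whose Jacobian is isogenous to a power of an elliptic curve of bounded
height, assuming Sato--Tate equidistribution, and Chen, Lu, and
Zuo~\cite{CLZ} treated products of elliptic curves satisfying such an
equidistribution law. The idea of applying a genus bound over finite
fields to the components of a bad fiber appears in these works, where it
is combined with an inequality of heights. Corollary~\ref{C:height}
allows factors of any dimension, needs no equidistribution, and is
polynomial in the height. Its proof uses only one prime of $K$.

An elliptic curve is principally polarized, and by the theory of complex
multiplication its discriminant is bounded in terms of the degree of its
number field of definition. Applying Theorem~\ref{T:main} at a prime
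above $2$, we obtain the following.

\begin{corollary}
\label{C:split}
Let $E_1,\ldots,E_s$ be pairwise non-isogenous elliptic curves over a
number field $K$ of degree $D$. If the Jacobian of a curve $C$ over $K$
has an isogeny of exponent $n$ to a product of powers of the $E_i$, then
the genus of $C$ is at most $c\,n^\kappa$, where $\kappa$ is absolute and
$c$ depends only on $D$.
\end{corollary}

We do not know how to remove the dependence on $n$, so we do not settle
the question of Ekedahl and Serre over number fields.

We prove Theorem~\ref{T:main} in Section~\ref{S:proof}. The components
and the nodes of the stable reduction of $C$ give short vectors in the
duals of the lattices $\Hom(\Jac C,A_i)$, and we turn these into more
maps of low degree than a curve of large genus can have. We deduce
Corollary~\ref{C:height} in Section~\ref{S:height}. In
Section~\ref{S:FM} we show that, under the Frey--Mazur conjecture, the
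genus of a curve over $\QQ$ with completely split Jacobian is bounded by
a power of the number of distinct isogeny factors.

\subsubsection*{Conventions and notation.}
Curves are smooth, projective, and geometrically connected. Homomorphisms,
isogenies, and simplicity refer to the ground field unless we say
otherwise. We write $h$ for the stable Faltings height and $A^\vee$ for
the dual of an abelian variety $A$. The determinant of a Euclidean
lattice is the determinant of its Gram matrix.

\section{Proof of Theorem~\ref{T:main}}
\label{S:proof}

In this section a quantity is \emph{small} if its absolute value is at
most $c\,n^\kappa$, with $\kappa$ depending only on $d$ and $c$ only on
$q$ and $d$. We must show that $g$ is small. We may assume that $g\ge2$
and that every $m_i$ is positive.

Let $(X,\lambda)$ and $(Y,\mu)$ be polarized abelian varieties. For
$\varphi,\varphi'\in\Hom(X,Y)\otimes\QQ$, set
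\[
\varphi^\dagger=\lambda^{-1}\varphi^\vee\mu,\qquad
\langle\varphi,\varphi'\rangle=\Tr(\varphi\varphi'^\dagger),\qquad
\|\varphi\|^2=\langle\varphi,\varphi\rangle .
\]
By the positivity of the Rosati involution~\cite[\S21]{mumford}, this
pairing is positive definite, the eigenvalues of $\varphi\varphi^\dagger$
are real and nonnegative, and the norm of a composition is at most the
product of the norms. On $\Hom(X,Y)$ the pairing takes values in
$(\deg\lambda)^{-1}\ZZ$. The lattice $\End X$ has determinant $\disc X$,
because the involution $\dagger$ has determinant $\pm1$.

We will use the following consequence of Hermite's reduction theory.
\begin{enumerate}
\item[(H)] Suppose a Euclidean lattice has rank at most $4d^2$ and small
determinant, and its pairing takes values in $\delta^{-1}\ZZ$ for a small
integer $\delta$. Then it has a basis of vectors of small norm.
\end{enumerate}

Give $J=\Jac C$ its principal polarization $\lambda_J$, and give $A_i$ a
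polarization $\lambda_i$ of degree $\delta_i\le n$. The ring
$\OO_i=\End A_i$ is an order in a division algebra; let $\rho_i$ be its
rank. Let $\nu$ be the exponent of $\psi$, let
$\varphi_{i1},\ldots,\varphi_{im_i}\colon J\to A_i$ be the components of
$\psi$, and set
\[
\Lambda_i=\OO_i\varphi_{i1}\oplus\cdots\oplus\OO_i\varphi_{im_i}
\subseteq\Hom(J,A_i).
\]
This is an integral lattice. Our first lemma says that these lattices
have few independent short vectors.

\begin{lemma}
\label{L:few}
For $B\ge1$, let $\mu_i(B)$ be the dimension over $\OO_i\otimes\QQ$ of
the span of the $\varphi\in\Lambda_i$ with $\|\varphi\|^2\le B$. Then
\[
\sum_i\mu_i(B)\dim A_i\le(3B/2)^2 .
\]
\end{lemma}

\begin{proof}
For each $i$ choose $\mu_i(B)$ independent elements with
$\|\varphi\|^2\le B$. Together they map $J$ to $P=\prod A_i^{\mu_i(B)}$,
and we may assume that $P\ne0$. The map is surjective, since otherwise a
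nonzero homomorphism from $P$ to some $A_i$ would kill its image.

Now work over $\overline K$ and embed $C$ in $J$. If $\mathcal L$ is a
line bundle that induces $\lambda_i$, then $\varphi^*\mathcal L$ has
degree $\|\varphi\|^2/2$ on $C$, and $\mathcal L^3$ is very ample. So the
function field of the image of $C$ in $P$ is generated by functions of
degree at most $B'=3B/2$ on $C$. This image generates $P$, so it is
enough to show that its function field has genus at most $B'^2$.

Adjoin the generators one at a time, starting with a rational subfield.
Suppose $F$ has genus $\gamma$ and index $t$ in $\overline K(C)$, and
$F'=F(f)$ has genus $\gamma'$ and index $t'$. Set $a=[F':F]=t/t'$ and
$b=[F':\overline K(f)]$, so that $t'b\le B'$. Castelnuovo's
inequality~\cite[Thm.~3.11.3]{stichtenoth} says that
$\gamma'\le a\gamma+(a-1)(b-1)$, and therefore
\[
t'\gamma'\le t\gamma+(a-1)B'.
\]
The product of the successive values of $a$ is at most $B'$, so the sum
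of the values of $a-1$ is less than $B'$. The lemma follows.
\end{proof}

The next lemma lets us look for short vectors in the dual lattice
$\Lambda_i^\vee$ instead.

\begin{lemma}
\label{L:dual}
The small integer $N_i=\nu^2\delta_i^2\disc A_i$ satisfies
$N_i\Lambda_i^\vee\subseteq\Lambda_i$.
\end{lemma}

\begin{proof}
Give the target of $\psi$ the product polarization $\lambda$. Since the
$A_i$ are pairwise non-isogenous, $\psi\psi^\dagger$ is block diagonal,
with blocks $G_i=(\varphi_{ij}\varphi_{ik}^\dagger)_{j,k}$. The map
$\psi'=\nu\psi^{-1}$ is a homomorphism, and
\[
(\psi\psi^\dagger)^{-1}=\nu^{-2}\lambda^{-1}\psi'^\vee\lambda_J\psi'.
\]
Hence $\nu^2\delta_iG_i^{-1}$ has entries in $\OO_i$.

Let $\varphi=\sum_ja_j\varphi_{ij}$ lie in $\Lambda_i^\vee$, and set
$b_k=\varphi\varphi_{ik}^\dagger$, so that $(b_k)=(a_j)G_i$. For
$x\in\OO_i$ we have
$\Tr(b_kx^\dagger)=\langle\varphi,x\varphi_{ik}\rangle\in\ZZ$. Since
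$\OO_i^\dagger\supseteq\delta_i\OO_i$, it follows that
$(\delta_i\disc A_i)\,b_k\in\OO_i$. Thus $N_ia_j\in\OO_i$ for all $j$.
\end{proof}

We turn to the reduction of $C$. Choose $m\in\{3,4\}$ coprime to $q$,
adjoin to $K$ the $m$-torsion of all of the $A_i$, and complete at an
extension of the valuation. The residue degree divides the exponent of
$\GL_{2d}(\ZZ/m\ZZ)$, so the size $Q$ of the new residue field is bounded
in terms of $q$ and $d$. Over the new field the $A_i$ have semistable
reduction, by Raynaud's criterion~\cite[Exp.~IX, 4.7]{SGA7}. Hence so
does $J$, and $C$ has stable reduction~\cite[Thm.~2.4]{DM}. The symbols
$\OO_i$ and $\Lambda_i$ keep their original meaning.

If $A$ has semistable reduction, the identity component of its special
fiber is an extension of an abelian variety $\bar A$ by a torus. Let
$X(A)$ be the geometric character group of the torus. We need three
standard facts; see~\cite[Exp.~IX]{SGA7} and \cite[Chs.~II, III]{FC}.
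\begin{enumerate}
\item[(R1)] A homomorphism $\varphi$ induces a map $\bar\varphi$ on
abelian parts and a map $\varphi^*$, in the opposite direction, on
character groups. If $\varphi$ is an endomorphism, then the
characteristic polynomials of $\bar\varphi$ and $\varphi^*$ divide that
of $\varphi$.
\item[(R2)] A polarization of $A$ induces a polarization of $\bar A$ and
a positive definite monodromy form $(\cdot,\cdot)$ on $X(A)\otimes\RR$.
The maps induced by $\varphi^\dagger$ are the adjoints of the maps
induced by $\varphi$.
\item[(R3)] Over $\overline\FF_Q$, the polarized variety $\bar J$ is the
product of the Jacobians of the normalized components $C_v$ of the stable
fiber. The group $X(J)$ is the first homology group of the dual graph,
and
\[
(\gamma,\gamma)=\sum_e l_e\,x_e(\gamma)^2,
\]
where $l_e>0$ is the thickness of the node $e$ and $x_e(\gamma)\in\ZZ$ is
the coefficient of the edge $e$ in the cycle $\gamma$.
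\end{enumerate}

Let $\tau_i$ be the rank of $X(A_i)$, and let $\tau=\sum m_i\tau_i$ be
the rank of $X(J)$. Then
\[
g\le\alpha+\tau,\qquad\text{where}\quad
\alpha=\sum_{\bar A_i\ne0}m_i\dim A_i .
\]
We bound $\alpha$ and $\tau$ separately. The bound on $\alpha$ rests on
the following lemma.

\begin{lemma}
\label{L:components}
The curves $C_v$ belong to a finite set of isomorphism classes that
depends only on $q$ and $d$.
\end{lemma}

\begin{proof}
The Frobenius eigenvalues of the abelian varieties of dimension at most
$d$ over $\FF_Q$ form a finite set, say of size $\sigma$. This set
contains the eigenvalues of $\bar J$, which is isogenous to
$\prod\bar A_i^{m_i}$. Suppose $C_v$ has positive genus and its Frobenius
orbit has length $f$. Then $C_v$ is defined over $\FF_{Q^f}$, and if
$p(x)$ is its Weil polynomial then $p(x^f)$ divides the Weil polynomial
of $\bar J$. So $f\le\sigma$, and $p$ has at most $\sigma$ distinct
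roots.

Elkies, Howe, and Ritzenthaler~\cite[Thm.~1.1]{EHR} deduce from the
nonnegativity of point counts that a curve over $\FF_r$ with at most
$\sigma$ distinct Frobenius angles in $[0,\pi]$ has genus at most
$23\sigma^2r^{2\sigma}\log r$. Thus both the genus of $C_v$ and its field
of definition are bounded, and only finitely many curves remain.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}, part \textup{1:} $\alpha$ is small]
Fix $i$ with $\bar A_i\ne0$. In this proof, homomorphisms between special
fibers are taken over $\overline\FF_Q$. We claim that
$\Hom(\bar J,\bar A_i)$ is spanned by elements of small norm. By (R3) it
is enough to prove this for each $\Hom(\Jac C_v,\bar A_i)$.

There are only finitely many abelian varieties of dimension at most $d$
over $\FF_Q$~\cite{zarhin}. Fix a polarization $\lambda_0$ on each of
them. By Lemma~\ref{L:components}, the group $\Hom(\Jac C_v,\bar A_i)$
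has a basis $(\chi_j)$ whose norms with respect to $\lambda_0$ are
bounded in terms of $q$ and $d$.

View $\End\bar A_i$ as the lattice of maps from $(\bar A_i,\lambda_0)$ to
$(\bar A_i,\bar\lambda_i)$. Its determinant is the determinant of the
Rosati form of $\lambda_0$ times the determinant of left multiplication
by $\lambda_0^{-1}\bar\lambda_i$. This is small, because
$\bar\lambda_i$ has exponent at most $\delta_i$. By (H), the lattice has
a basis $(a_k)$ of small norm. The compositions $a_k\chi_j$ span
$\Hom(\Jac C_v,\bar A_i)$ and have small norm with respect to
$\bar\lambda_i$. This proves the claim.

Each $\chi\in\Hom(\bar J,\bar A_i)$ defines an integer-valued functional
$\varphi\mapsto\langle\bar\varphi,\chi\rangle$ on $\Lambda_i$. By (R1)
and (R2) we have $\|\bar\varphi\|\le\|\varphi\|$, so this functional is
an element of $\Lambda_i^\vee$ of norm at most $\|\chi\|$. If
$\varphi\ne0$ then $\varphi\varphi^\dagger$ is an isogeny of the simple
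variety $A_i$, and so $\bar\varphi\ne0$. Therefore the functionals that
come from a spanning set of $\chi$ span $\Lambda_i^\vee\otimes\QQ$.

By the claim and Lemma~\ref{L:dual}, there is a small $B$ such that
$\mu_i(B)=m_i$ whenever $\bar A_i\ne0$. Lemma~\ref{L:few} now gives
$\alpha\le(3B/2)^2$.
\end{proof}

For the toric part we first put each $X(A_i)$ in nearly diagonal form.
It is a right $\OO_i$-module by the rule $wa=a^*w$. We write
$|w|^2=(w,w)$.

\begin{lemma}
\label{L:reduced}
Suppose $\tau_i>0$, and set $r_i=\tau_i/\rho_i$. There are elements
$w_{i1},\ldots,w_{ir_i}$ of $X(A_i)$ that generate a free submodule of
small index, and a small $S\ge1$, such that for all
$z_a\in\OO_i\otimes\RR$ we have
\[
S^{-1}\sum_a|w_{ia}|^2\|z_a\|^2\le\Bigl|\sum_aw_{ia}z_a\Bigr|^2
\le S\sum_a|w_{ia}|^2\|z_a\|^2 .
\]
\end{lemma}

\begin{proof}
We drop the index $i$ and write $W=X(A)$. By (H), the ring $\OO$ has a
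basis $(\omega_k)$ of small norm. Its Gram matrix has determinant at
least $1$, so $\|z\|$ agrees, up to small factors, with the Euclidean
norm of the coordinates of $z$. By (R1) and (R2), the operator norm of
$\omega_k$ on $W\otimes\RR$ is at most $\|\omega_k\|$.

Let $w_a$ be a shortest vector of $W$ outside the rational span of
$w_1\OO,\ldots,w_{a-1}\OO$. That span has dimension $(a-1)\rho$, so
$|w_a|$ is at most the $j$-th successive minimum of $W$ for every
$j>(a-1)\rho$. Minkowski's second theorem gives
$\prod_a|w_a|^\rho\le c_d\covol W$, with $c_d$ depending only on $d$.

Let $I$ be the index of $\bigoplus w_a\OO$ in $W$. Form the matrix whose
columns are the vectors $w_a\omega_k/|w_a|$, written in an orthonormal
basis. It has size at most $d$, its entries are small, and the absolute
value of its determinant is
\[
I\covol W\Big/\prod_a|w_a|^\rho\ge I/c_d .
\]
So $I$ is small, and the inverse matrix has small entries. Both
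inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}, part \textup{2:} $\tau$ is small]
Assume that $\tau>0$. For each pair $\beta=(i,a)$ with $\tau_i>0$ and
$1\le a\le r_i$, set $\Lambda_\beta=\Lambda_i$ and $t_\beta=|w_{ia}|^2$.
Define
\[
u\colon\bigoplus_\beta\Lambda_\beta\longrightarrow X(J),\qquad
u(y)=\sum_\beta y_\beta^*w_\beta .
\]
The map $\psi^*\colon\bigoplus X(A_i)^{m_i}\to X(J)$ is injective, and its
cokernel is killed by $\nu$. By Lemma~\ref{L:reduced}, then, $u$ is
injective and its image has index at most $S^\tau$, after we enlarge the
small number $S$ if necessary. We claim that
\begin{equation}
\label{EQ:compare}
S^{-1}\sum_\beta t_\beta\|y_\beta\|^2\le\sum_e l_e\,x_e(u(y))^2
\le S\sum_\beta t_\beta\|y_\beta\|^2 .
\end{equation}

By (R2) we have
$(\varphi^*w,\varphi'^*w')=(w,(\varphi'\varphi^\dagger)^*w')$. So terms
with different values of $i$ are orthogonal, and we may fix $i$. The
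matrix $G_i$ is self-adjoint and positive definite. Applying
$G_i^{-1/2}$ to the $\varphi_{ij}$ gives a basis $(\varepsilon_k)$ of
$\Lambda_i\otimes\RR$ over $\OO_i\otimes\RR$ for which
$(\varepsilon_j\varepsilon_k^\dagger)$ is the identity matrix. If
$y_{ia}=\sum_kz_{ak}\varepsilon_k$, then
\[
\|y_{ia}\|^2=\sum_k\|z_{ak}\|^2
\qquad\text{and}\qquad
\Bigl|\sum_ay_{ia}^*w_{ia}\Bigr|^2=\sum_k\Bigl|\sum_aw_{ia}z_{ak}\Bigr|^2 .
\]
Now~\eqref{EQ:compare} follows from Lemma~\ref{L:reduced} and (R3).

We have no control over the individual numbers $t_\beta$ and $l_e$, but
we can compare their products. Contract the separating edges of the dual
graph, for which $x_e=0$. Then merge any two edges that meet at a vertex
of valence $2$, adding their lengths. This changes neither $X(J)$ nor its
form, and it leaves at most $3\tau$ edges. By Kirchhoff's formula,
\[
\det X(J)=\sum_P\prod_{e\in P}l_e,
\]
where $P$ runs over the complements of the spanning trees. There are at
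most $8^\tau$ terms; fix a $P$ that gives the largest. Take determinants
in the first inequality of~\eqref{EQ:compare}. Since
$\det\Lambda_\beta\ge1$, we find that
\begin{equation}
\label{EQ:det}
\prod_\beta t_\beta^{\rank\Lambda_\beta}\le(8S^3)^\tau\prod_{e\in P}l_e .
\end{equation}

The $\tau$ functionals $x_e\circ u$ with $e\in P$ are linearly
independent. Expand their determinant along the blocks of columns that
correspond to the $\Lambda_\beta$. Some term is nonzero, so $P$ has a
partition into sets $P_\beta$ of size $\rank\Lambda_\beta$ such that the
restrictions
\[
\xi_e=(x_e\circ u)|_{\Lambda_\beta}\in\Lambda_\beta^\vee
\qquad(e\in P_\beta)
\]
are linearly independent for each $\beta$. The second inequality
of~\eqref{EQ:compare} shows that $\|\xi_e\|^2\le St_\beta/l_e$. Together
with~\eqref{EQ:det}, this gives
$\prod_{e\in P}\|\xi_e\|^2\le(8S^4)^\tau$.

For $e\in P_{(i,a)}$ set $\eta_e=N_i\xi_e$. By Lemma~\ref{L:dual} this is
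a nonzero element of $\Lambda_i$, so $\|\eta_e\|^2\ge1$. Moreover
$\prod\|\eta_e\|^2\le R^\tau$ for some small $R\ge2$. Hence at least
$\tau/2$ of the edges in $P$ satisfy $\|\eta_e\|^2\le R^2$. On the other
hand, by linear independence $P_{(i,a)}$ contains at most
$\rho_i\,\mu_i(R^2)$ such edges. Since $r_i\rho_i=\tau_i\le\dim A_i$,
Lemma~\ref{L:few} gives
\[
\tau/2\le\sum_i\mu_i(R^2)\dim A_i\le(3R^2/2)^2 .
\]
So $\tau$ is small, and the theorem is proved.
\end{proof}

\begin{remark}
Part 2 makes no use of the finiteness of the residue field, and the bound
on $\tau$ depends only on $d$ and $n$.
\end{remark}

\section{Isogeny estimates}
\label{S:height}

In this section we prove Corollary~\ref{C:height}. We use the following
results.

\begin{theorem}[Masser--W\"ustholz, Gaudron--R\'emond]
\label{T:MW}
Let $X$ be an abelian variety over a number field $K$. There are
constants $\kappa$, depending only on $\dim X$, and $c$, depending only
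on $\dim X$ and $[K:\QQ]$, such that $M=c\max(1,h(X))^\kappa$ has these
properties\textup{:}
\begin{enumerate}
\item[(a)] If $Y$ is isogenous to $X$, there is an isogeny $X\to Y$ of
degree at most $M$.
\item[(b)] The variety $X$ has a polarization of degree at most $M$.
\item[(c)] We have $\disc X\le M$.
\end{enumerate}
\end{theorem}

Part (a) is proved in~\cite{MW2} and part (b) in~\cite{GR}. Part (c) is
proved in~\cite{MW1} when $X$ is principally polarized. The general case
follows from Zarhin's trick: the variety $Z=(X\times X^\vee)^4$ is
principally polarized and has height $8h(X)$, and $\End X$ is an
orthogonal direct summand of $\End Z$ for the form $\Tr(xy)$.

Applying (a) to $\Jac C$ itself would give constants that depend on the
genus. We apply it only to abelian subvarieties of bounded dimension.

\begin{proof}[Proof of Corollary~\textup{\ref{C:height}}]
Set $J=\Jac C$ and $h=\max(1,h(A))$. Call a quantity \emph{moderate} if
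it is at most $c\,h^\kappa$, with $\kappa$ depending only on $d$ and $c$
only on $d$ and $D$. Let $A_1,\ldots,A_s$ represent the simple factors of
$J$, so that $s\le d$. An isogeny changes the Faltings height by at most
half the logarithm of its degree. The height is also additive in products
and bounded below in terms of the dimension. So by
Theorem~\ref{T:MW}(a), each $h(A_i)$ is at most a constant times $h$. By
(b) and (c), each $A_i$ has moderate discriminant and a polarization of
moderate degree. It remains to find an isogeny of moderate exponent.

Embed $K$ in $\CC$. Let $H=H_1(J(\CC),\ZZ)$, and let $H'$ be the sum of
the groups $f_*H_1(A_i(\CC),\ZZ)$ over all $i$ and all
$f\in\Hom(A_i,J)$. This subgroup has finite index. Let
$e_1,\ldots,e_{2d}$ be a basis of $H_1(A(\CC),\QQ)$. Every $v\in H$ can
be written as $\sum_jf_{j*}e_j$ with $f_j\in\Hom(A,J)\otimes\QQ$. So $v$
lies in $H_1(Y(\CC),\ZZ)$ for an abelian subvariety $Y\subseteq J$ that
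is a quotient of $A^{2d}$. Since $\dim Y\le2d^2$,
Theorem~\ref{T:MW}(a) gives an isogeny of moderate degree from a product
of powers of the $A_i$ to $Y$, and this degree kills the class of $v$ in
$H/H'$. The exponent of a finite abelian group is the order of one of its
elements, so $H/H'$ has moderate exponent.

Next we find a free submodule of the right $\OO_i$-module
$L=\Hom(A_i,J)$ whose quotient has moderate exponent. Let $\OO'$ be a
maximal order containing $\OO_i$. The index $k=[\OO':\OO_i]$ is at most
$(\disc A_i)^{1/2}$. The module $L\OO'$ is the direct sum of a free
$\OO'$-module and one right ideal $I$~\cite[Thm.~27.8]{reiner}. By
Minkowski's theorem there is a nonzero $x\in I$ with
$\|x\|^{\rho_i}\le c_d\covol I$, and then
\[
k':=[I:x\OO']\le\frac{\|x\|^{\rho_i}\covol\OO'}{\covol I}
\le c_d(\disc A_i)^{1/2}.
\]
So $L\OO'$ has a free submodule of index $k'$, with basis $(x_j)$, say.
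The elements $kx_j$ lie in $L$, and they generate a free $\OO_i$-module
that contains $k^2k'L$.

Taken together for all $i$, the bases of these free modules define an
isogeny $\prod A_i^{m_i}\to J$. Its image on homology contains a moderate
multiple of $H'$, because $s\le d$. So this isogeny has moderate exponent
$\nu$, and $\nu$ times its inverse is an isogeny $J\to\prod A_i^{m_i}$ of
exponent at most $\nu$. The corollary now follows from
Theorem~\ref{T:main}, applied at a prime of $K$ above $2$.
\end{proof}

\begin{remark}
It is conjectured that the bounds in Theorem~\ref{T:MW} hold with $M$
independent of the height; see~\cite{remond}. If so, the same proof bounds
the genus in Corollary~\ref{C:height} in terms of $d$ and $D$ alone.
\end{remark}

\section{Application: Completely split Jacobians over $\QQ$}
\label{S:FM}

We use the Frey--Mazur conjecture in the following form
(see~\cite{darmon}): there is an integer $N_0\ge1$ such that two elliptic
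curves over $\QQ$ are isogenous whenever their $N$-torsion groups are
isomorphic Galois modules for some integer $N>N_0$.

\begin{theorem}
\label{T:FM}
Assume the Frey--Mazur conjecture. There are constants $c$ and $\kappa$
with the following property. If $C$ is a curve over $\QQ$ whose Jacobian
is isogenous to a product of powers of $s\ge1$ elliptic curves, then the
genus of $C$ is at most $c\,s^\kappa$.
\end{theorem}

Let $G$ be the absolute Galois group of $\QQ$. For a prime $\ell$, set
$R=\ZZ_\ell[G]$, and let $b=b_\ell$ be the $\ell$-adic valuation of
$8\operatorname{lcm}(1,\ldots,163)$. The next two lemmas are
unconditional.

\begin{lemma}
\label{L:galois}
Let $E$ and $E'$ be elliptic curves over $\QQ$, with $\ell$-adic Tate
modules $T$ and $T'$.
\begin{enumerate}
\item[(a)] The image of $R$ in $\End_{\ZZ_\ell}T$ contains
$\ell^b\End_{\ZZ_\ell}T$.
\item[(b)] Suppose the traces of $G$ on $T$ and $T'$ agree modulo
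$\ell^k$, where $k>3b$. Then $E$ and $E'$ are isogenous to curves whose
$\ell^{k-3b}$-torsion groups are isomorphic Galois modules.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1$ and $e_2$ generate the eigenspaces in $T$ of a complex
conjugation $\iota$, for the eigenvalues $1$ and $-1$. Their span $T_0$
contains $2T$. For $\sigma\in G$ write
$\sigma e_1=\alpha_\sigma e_1+\gamma_\sigma e_2$. If every
$\gamma_\sigma$ lies in $\ell^w\ZZ_\ell$, with $w\ge0$, then $e_1$ spans a
Galois-stable cyclic subgroup of order $\ell^w$ in $T/\ell^wT$. In that
case $\ell^w\le163$, by the theorems of Mazur~\cite{mazur} and
Kenku~\cite{kenku}. So some $\gamma_\sigma$ has valuation at most
$w_0=\lfloor\log_\ell163\rfloor$.

The element $(1-\iota)\sigma(1+\iota)$ sends $e_1$ to
$4\gamma_\sigma e_2$ and kills $e_2$. The same argument applies with
$e_1$ and $e_2$ exchanged, and $1\pm\iota$ are twice the coordinate
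projections. Therefore the image of $R$ contains
$4\ell^{w_0}\End_{\ZZ_\ell}T_0$, which contains
$8\ell^{w_0}\End_{\ZZ_\ell}T$. This proves (a).

For (b), suppose that $x\in R$ kills $T$. Then for every $y\in R$ the
trace of $xy$ on $T'$ is divisible by $\ell^k$. By (a) for $E'$, it
follows that $xT'\subseteq\ell^{k-b}T'$.

Choose a primitive $v\in T$, and choose $\varepsilon\in R$ that acts on
$T$ as $\ell^b$ times a projection onto $\ZZ_\ell v$. Its trace on $T'$
has valuation $b$, so there is a $v'\in\varepsilon T'$ that does not lie
in $\ell^{b+1}T'$. By (a), the lattices $U=Rv$ and $U'=Rv'$ contain
$\ell^bT$ and $\ell^{2b}T'$. If $xv=0$ then $x\varepsilon$ kills $T$, so
\[
xv'\in\ell^{k-b}T'\subseteq\ell^{k-3b}U'.
\]
Thus $v\mapsto v'$ defines a surjection
$U/\ell^{k-3b}U\to U'/\ell^{k-3b}U'$ of Galois modules. It is an
isomorphism, because the two groups have the same order. Finally, $U$ and
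$U'$ are the Tate modules of curves isogenous to $E$ and $E'$.
\end{proof}

Separating one curve from the others one at a time would cost a factor
exponential in $s$. A halving argument, of the kind used for the
Sauer--Shelah lemma, makes the cost polynomial.

\begin{lemma}
\label{L:halving}
Let $\mathcal T$ be a $\ZZ_\ell$-subalgebra of $\ZZ_\ell^s$, viewed as an
algebra of functions on $\{1,\ldots,s\}$, and suppose that $\mathcal T$
separates points modulo $\ell^k$. Set $r=\lfloor\log_2s\rfloor$. Then
$\mathcal T$ contains $((\ell^k-1)!)^r\,\ZZ_\ell^s$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, it is enough to show that $\FF_\ell^s$ is spanned by
the reductions of the products of $r$ functions $\binom{t}{a}$, with
$t\in\mathcal T$ and $0\le a<\ell^k$. For fixed $t$, these binomial
coefficients span all $\FF_\ell$-valued functions of $t\bmod\ell^k$. So
the span of the products contains the indicator function of every set
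defined by at most $r$ congruences of the form $t\equiv a\pmod{\ell^k}$.

Suppose a nonzero linear form on $\FF_\ell^s$ kills this span. If its
support has more than one point, then some congruence selects a nonempty
subset containing at most half of the support. After at most $r$ such
steps exactly one point of the support remains. The linear form does not
kill the corresponding indicator function, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:FM}}]
We may assume that the elliptic curves $E_1,\ldots,E_s$ are pairwise
non-isogenous. Fix a prime $\ell$, let $T_i$ be the Tate module of $E_i$,
and set $\mathcal M=\prod_i\End_{\ZZ_\ell}T_i$. Let $k$ be the least
integer with $\ell^{k-3b}>N_0$. By Lemma~\ref{L:galois}(b) and the
conjecture, no two of the $T_i$ have the same traces modulo $\ell^k$.

Let $\chi$ be the cyclotomic character. For $\sigma\in G$, the element
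$\sigma+\chi(\sigma)\sigma^{-1}$ of $R$ acts on each $T_i$ as
multiplication by the trace of $\sigma$ on $T_i$. Apply
Lemma~\ref{L:halving} to the subalgebra of the center of $\mathcal M$
generated by these elements. Together with Lemma~\ref{L:galois}(a), it
shows that the image of $R$ contains $\ell^{a_\ell}\mathcal M$, where
\[
a_\ell=b+\lfloor\log_2s\rfloor\,v_\ell\bigl((\ell^k-1)!\bigr).
\]
If $\ell>\max(163,N_0)$ then $b=0$ and $k=1$, so $a_\ell=0$. Therefore
$n=\prod_\ell\ell^{a_\ell}$ is at most a constant times a fixed power
of $s$.

Let $T$ be the Tate module of $J=\Jac C$. The algebra $\mathcal M$ acts
on $T\otimes\QQ_\ell$. For $v\in T$, the rule $x\mapsto\ell^{a_\ell}xv$
gives a Galois-equivariant map $\mathcal M\to T$ whose image contains
$\ell^{a_\ell}v$. As a Galois module, $\mathcal M$ is $\bigoplus T_i^2$.
So the images of the equivariant maps $T_i\to T$ generate a submodule
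that contains $\ell^{a_\ell}T$. By Faltings's theorem~\cite{faltings},
these maps are the elements of $\Hom(E_i,J)\otimes\ZZ_\ell$.

Since $\End E_i=\ZZ$, a choice of $\ZZ$-bases of the groups
$\Hom(E_i,J)$ defines an isogeny $\prod E_i^{m_i}\to J$, and we have just
shown that its exponent divides $n$. There is then an isogeny in the
other direction whose exponent divides $n$, and Corollary~\ref{C:split}
completes the proof.
\end{proof}

\end{document}
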